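\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\interior}{\operatorname{int}}

\begin{document}

\title{Casson handles and cyclic actions on 4-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an exotic $\R^4$ can be the orbit space of a smooth finite
cyclic action on the standard $\R^4$. In fact every slice $\R^4$, with any
choice of Casson handles, contains a proper plane all of whose finite cyclic
branched covers are standard. As a consequence, for each $n\geq 2$ the
standard $\R^4$ has uncountably many smooth $\Z/n$-actions which are
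topologically conjugate to a rotation and have pairwise non-diffeomorphic
orbit spaces. We also find an obstruction: when $n$ is a prime power, neither
Freedman's large exotic $\R^4$ nor the universal $\R^4$ is such an orbit
space.
\end{abstract}

\maketitle

\section{Introduction}

Non-linear cyclic actions on $4$-space are usually found as deck groups of
branched coverings. The counterexamples to the generalized Smith conjecture
\cite{Gi} give smooth actions on the standard $\R^4$ which are non-linear
already in the topological category. Many smooth actions are also known which
are topologically linear but not smoothly linear \cite{G2}, \cite{KS},
\cite{G3}, \cite{El}. In the examples in this literature the manifold carrying
the action is an exotic $\R^4$, while the orbit space is often standard. We
consider the reverse situation.

\begin{question}\label{question}
Can an exotic $\R^4$ be the orbit space of a smooth action of a finite cyclic
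group on the standard $\R^4$? If so, which exotic $\R^4$'s occur?
\end{question}

Here the action is free away from a fixed plane. The orbit space $R$ is
smoothed in the usual way, so that near the fixed set the quotient map has the
form $(z,w)\mapsto(z^n,w)$. Equivalently, one asks for a smooth proper plane
$P\subset R$ such that the $n$-fold cyclic cover of $R$ branched along $P$ is
the standard $\R^4$. We have not seen the question in print in this form. It
is the counterpart of Gompf's question whether an exotic plane in the standard
$\R^4$ can have a standard double branched cover \cite[Questions 6.3]{G3},
which is recorded as open in \cite{El}. Both are cases of the problem whether
a topologically linear smooth action on the standard $\R^4$ has to be smoothly
linear.

Recall that a \emph{slice $\R^4$} is obtained from the exterior of a finite
collection of disjoint smooth disks in the $4$-ball by attaching $0$-framed
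Casson handles to the meridians and deleting the remaining boundary. It is
homeomorphic to $\R^4$ by Freedman's theorem \cite{F}. We prove that all of
these manifolds occur.

\begin{thm}\label{main}
Every slice $\R^4$ contains a smooth proper plane $P$ with the following
property. For each $n\geq 2$, the $n$-fold cyclic cover branched along $P$ is
diffeomorphic to the standard $\R^4$, by a diffeomorphism which takes the
preimage of $P$ to a linear plane.
\end{thm}

There is no restriction on the number or the signs of the double points in the
Casson handles. The theorem therefore applies to the ribbon $\R^4$'s of
DeMichelis and Freedman \cite{DF}, which carry the difference between any two
homeomorphic closed simply connected smooth $4$-manifolds, and which fall into
uncountably many diffeomorphism types. It also applies to the explicit exotic
$\R^4$'s of \cite{BG} and \cite{EHL}.

\begin{corollary}\label{actions}
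Let $n\geq 2$. Every slice $\R^4$ is the orbit space of a smooth action of
$\Z/n$ on the standard $\R^4$ which fixes a linear plane and is topologically
conjugate to a rotation. In particular, there are uncountably many such
actions with pairwise non-diffeomorphic orbit spaces, and no two of these are
smoothly conjugate.
\end{corollary}

Only the topological conjugacy needs an argument. A locally flat proper plane
in $\R^4$ is topologically equivalent to a linear one if its complement has
fundamental group $\Z$, both globally and at infinity (\cite{V},
\cite[9.3A, 11.7A]{FQ}; see \cite{T} for this formulation). Let $(R,P)$ be as
in theorem \ref{main}, with double cover $\pi\colon(\R^4,\R^2)\to(R,P)$. A
loop in $R\smallsetminus P$ which has linking number zero with $P$ lifts to a
null-homotopic loop in $\R^4\smallsetminus\R^2$, so
$\pi_1(R\smallsetminus P)\cong\Z$. Given a compact set $C\subset R$, choose a
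round ball $B\supset\pi^{-1}(C)$ centered on $\R^2$. If the loop also misses
$\pi(B)$, then its lift contracts in
$\R^4\smallsetminus(B\cup\R^2)\simeq S^1$, and so the loop contracts in
$R\smallsetminus(C\cup P)$. This is the condition at infinity. Hence $(R,P)$
is homeomorphic to $(\R^4,\R^2)$, and a lift of the homeomorphism conjugates
the deck group to a group of rotations. \qed

\medskip

The classical large exotic $\R^4$'s behave differently.

\begin{thm}\label{obstruction}
Let $R$ be a smoothing of $\R^4$, let $n$ be a prime power, and suppose that
the $n$-fold cyclic cover of $R$ branched along some smooth proper plane is
the standard $\R^4$. Let $X$ be a closed simply connected topological
$4$-manifold with definite intersection form. If some smoothing of
$X\smallsetminus\{\mathrm{pt}\}$ is diffeomorphic to $R$ outside compact sets,
then the form of $X$ is diagonalizable over $\Z$.
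\end{thm}

It follows (corollary \ref{large}) that Freedman's original exotic $\R^4$ and
the universal $\R^4$ of \cite{FT} are not orbit spaces of actions of prime
power order. Thus the first part of question \ref{question} has a positive
answer, and the answer to the second part is not ``all of them''. We do not
obtain a complete classification; the cases left open are listed at the end of
the paper.

Theorem \ref{main} is proved in section \ref{covers}. The proof uses an
observation of Krushkal \cite[Section 2]{K}: in a suitable double cover of a
capped grope, one finds disjoint smooth disks by surgering along different
caps in the two sheets. His cover is unbranched and is defined only on a
neighborhood of the grope. We need covers of every order, branched along
unknotted disks in a prescribed Casson tower, so that they extend over the
ambient manifold and leave the $4$-ball unchanged. Section \ref{definite}
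contains the proof of theorem \ref{obstruction}. It combines Baraglia's
version of Donaldson's theorem for families \cite{Ba} with the fact that a
smooth bundle with fiber the standard $\R^4$ is a vector bundle.

\section{Cyclic covers of the slice $\R^4$'s}\label{covers}

This section is devoted to theorem \ref{main}. The main step is to find, in
any Casson tower of height three, a system of unknotted disks such that in the
branched covers all lifts of the attaching circle bound disjoint smooth disks.
Doing this at every third stage of the Casson handles produces an exhaustion
of the cover by standard balls. Everything in this section is smooth.

Let $h=D^2\times D^2$ be a $2$-handle, with attaching region
$\partial_-h=S^1\times D^2$, attaching circle $\gamma=S^1\times 0$, and belt
region $\partial_+h=D^2\times S^1$. We use the standard description of Casson
towers as subsets of $h$ \cite{C}, \cite[Section 2]{F}, \cite[Chapter 6]{GS}.
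Choose disjoint disks $D_1,\ldots,D_r$ in the interior of $D^2$ and consider
the parallel handles $h_i=D_i\times D^2$. The untwisted Whitehead double of
the core of $\partial_+h_i$, with either clasp, is unknotted in
$\partial h_i$ and bounds a standard disk $F_i\subset h_i$. A tubular
neighborhood $h_i'$ of $F_i$ is again a $2$-handle, with cocore $F_i$, and
$h\smallsetminus\bigcup\interior h_i'$ is a kinky handle with $r$ double
points. Repeating the construction in each $h_i'$ gives the Casson towers. A
Casson handle is the complement in $h\smallsetminus\partial_+h$ of the
intersection of the resulting nested sequence of unions of handles.

\begin{defi}
A \emph{trivial system} in $h$ is a finite union $A$ of disjoint oriented
properly embedded disks which are boundary parallel into
$\interior\partial_+h$, through disjoint $3$-balls missing $\partial_-h$.
Trivial systems in the $4$-ball are defined in the same way, with
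$\partial_-$ empty.
\end{defi}

Given $n\geq 2$, let $\widetilde h$ be the $n$-fold cyclic cover of $h$
branched along $A$ in which each oriented meridian of $A$ is sent to
$1\in\Z/n$. The circle $\gamma$ has $n$ lifts $\gamma^j$, $j\in\Z/n$, numbered
so that the generator of the deck group takes $\gamma^j$ to $\gamma^{j+1}$. We
will use two elementary facts.

\smallskip
(a) Cutting along the $3$-balls shows that $\widetilde h$ is a
$1$-handlebody, so $H_2(\widetilde h)=0$. Consequently any embedded disk in
$\widetilde h$ bounded by $\gamma^j$ induces the same framing on $\gamma^j$,
namely the lift of the framing of $h$.

\smallskip
(b) Let $A$ be a trivial system in $h$, and let
$h'\subset h\smallsetminus A$ be a union of handles, given as a tubular
neighborhood of disjoint proper disks with boundaries in
$\interior\partial_+h$. If $A'$ is a trivial system in $h'$, then $A\cup A'$
is a trivial system in $h$. Indeed, the disks of $A'$ can be shrunk along
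their $3$-balls, in the complement of $A$, until they miss the $3$-balls of
$A$. The same holds with the $4$-ball in place of $h$.

\begin{defi}
Let $T\subset h$ be a Casson tower, and let $A$ be a trivial system in $h$
which is contained in $T$. A subset $I\subset\Z/n$ is \emph{slice} for
$(T,A)$ if the circles $\gamma^j$, $j\in I$, bound disjoint properly embedded
disks in the preimage of $T\smallsetminus A$ in $\widetilde h$.
\end{defi}

By applying deck transformations, one sees that a translate of a slice set is
slice.

In the next two lemmas all branch disks will lie in the handles $h_i$. The
core of $h$ is the union of a planar surface and the cores of the $h_i$. This
surface lifts to $n$ disjoint copies, each joining one lift of $\gamma$ to one
lift of the attaching circle of every $h_i$. It is therefore enough to prove
the lemmas when the first stage has a single double point. In that case we
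write $F$ for the Whitehead disk, $K$ for its boundary, and $h'$ for its
tubular neighborhood. Both statements are unchanged by passing to the mirror
image, so the sign of the clasp does not matter.

\begin{lemma}\label{top}
Every Casson tower $T$ of height one contains a trivial system $A$ such that,
for all $n\geq 2$, every $I\subset\Z/n$ with $I\cap(I+1)=\emptyset$ is slice
for $(T,A)$.
\end{lemma}

\begin{proof}
We describe a link $\gamma\cup K\cup\alpha$ in $\R^3\subset S^3$. Let $\alpha$
and $K$ be the circles of radius $2$ about the $x$-axis in the planes $x=1$
and $x=3$ respectively. Let $Q$ be the rectangle
$[0,5]\times[-1,1]\times\{0\}$. The curve $\gamma$ consists of the three sides
of $Q$ other than $\{x=0\}$, together with the polygonal arc $s$ whose
successive vertices are
\begin{gather*}
(0,1,0),\quad(0,1,-3),\quad(2,0,-3),\quad(2,0,3),\\
(4,0,3),\quad(4,0,-3),\quad(0,-1,-3),\quad(0,-1,0).
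\end{gather*}
Thus $Q$ is a finger of $\gamma$ which passes through $\alpha$ and then
through $K$. The arc $s$ stays outside both circles. It pierces $Q$ upward
between $\alpha$ and $K$, and downward beyond $K$.

The link $\alpha\cup K$ is an unlink. So is $\gamma\cup\alpha$: once $K$ is
deleted, the arch of $s$ over $2\leq x\leq 4$ can be lowered to the plane
$z=-3$, and then the finger can be withdrawn from $\alpha$. Finally,
$\gamma\cup K$ is a Whitehead link. To see this, delete $\alpha$ and push the
part of $\gamma$ which runs from $(2,1,0)$ through $(0,1,-3)$ to $(2,0,0)$
across the box $[0,2]\times[0,1]\times[-3,0]$ to a straight segment. Four
strands of $\gamma$ cross the plane $x=3$, two inside $K$ and two outside. To
the left of this plane each inner strand is joined to an outer one by an
unknotted arc, with no clasp, and to the right they form a single clasp. Hence
$\gamma$ is a double of the core of the solid torus $S^3\smallsetminus K$, and
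it is an untwisted double because it is unknotted.

We may therefore identify $S^3$ with $\partial h$ so that $\gamma$ is the
attaching circle and $K$ is the Whitehead curve. Let $F$ and $A$ be the flat
disks bounded by $K$ and $\alpha$, pushed into $h$. They are disjoint, and $F$
is the standard disk. Since $\alpha$ also bounds a disk in
$S^3\smallsetminus\gamma$, and boundary parallel disks with the same boundary
are isotopic rel boundary, $A$ is a trivial system.

Now retract the finger, by moving the side $\{x=5\}$ of $Q$ to $\{x=0\}$. This
is a homotopy of $\gamma$ in the complement of $K\cup\alpha$ with two crossing
changes, at $(4,0,0)$ and $(2,0,0)$. It ends with an unknot which misses the
flat disks bounded by $K$ and $\alpha$, and so bounds a disk disjoint from
$K\cup\alpha$. Place the track of the homotopy, followed by this disk, in a
collar of $\partial h$ in which $F$ and $A$ are vertical. The result is an
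immersed disk $\Delta\subset h\smallsetminus(F\cup A)$ bounded by $\gamma$,
with two double points. Each double point loop runs along one side of the
finger and returns along $s$, so it has linking number $\pm1$ with $A$. It
follows that every lift of $\Delta$ is embedded, and that the lifts bounded by
$\gamma^i$ and $\gamma^j$ are disjoint unless $i-j=\pm1$.
\end{proof}

\begin{lemma}\label{shift}
Let $T$ be a Casson tower, obtained from its first stage by attaching towers
$T_i\subset h_i'$, $i=1,\ldots,r$. Let $A_i\subset T_i$ be trivial systems in
$h_i'$. Then $T$ contains a trivial system $A\supset\bigcup A_i$ with the
following property, for all $n\geq2$. If $I\subset\Z/n$ is slice for every
$(T_i,A_i)$, then $I\cup(I-1)$ is slice for $(T,A)$.
\end{lemma}

\begin{proof}
As explained above, we take $r=1$. Let $B_1\cup B_2$ be the Bing double of the
core of $\partial_+h$, so that $\gamma\cup B_1\cup B_2$ is the Borromean
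rings. The oriented smoothing of one crossing in one of the two clasps turns
the Bing double into the untwisted Whitehead double $K$. This is a band move,
along a band $\beta\subset\interior\partial_+h$ joining $B_1$ to $B_2$.

Fix a collar $S^3\times[0,1]$ of $\partial h=S^3\times 1$. The unlink
$B_1\cup B_2$ bounds standard disks, which we take to be vertical in the
collar. Truncate them at level $2/3$, attach $\beta$ at this level, and
continue with $K\times[2/3,1]$. Since $K$ is unknotted, the band is trivial
\cite{S}, and the disk so obtained is the standard disk $F$. Let
$\delta\subset\interior\partial_+h$ be a small disk which misses
$B_1\cup B_2$ and cuts across $\beta$ in one arc, contained in
$\interior\delta$. Set
$$A_0=(\delta\times\{1/3\})\cup(\partial\delta\times[1/3,1]).$$
This disk is disjoint from $F$, and it is boundary parallel through the
$3$-ball $\delta\times[1/3,1]$. By (b), $A=A_0\cup A_1$ is a trivial system.

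Next we find a capped surface. Draw the Borromean rings as three ellipses in
the coordinate planes, so that the flat disk of $\gamma$ meets $B_1$ in two
points and misses $B_2$. Tubing this disk along an arc of $B_1$ gives a genus
one surface $S$ disjoint from $B_1\cup B_2$. It has two dual caps. The cap
$C_1$ is a meridian disk of the tube; it meets $B_1$ once and misses $B_2$.
The cap $C_2$ is half of the flat disk of $B_1$; it meets $B_2$ once and
misses $B_1$. The caps lie in $S^3$ on opposite sides of $S$, so they are
framed and meet only in the common point of their boundaries. Place
$S\cup C_1\cup C_2$ at level $1/6$, and extend $S$ by $\gamma\times[1/6,1]$.
We obtain an embedded capped surface $S^c\subset h\smallsetminus A_0$ bounded
by $\gamma$. Its body misses $h'$, and each cap meets $h'$ in one normal disk
of $F$, that is, in a parallel copy of the core of $h'$.

Consider the loop which starts on $S$, follows $C_1$ to $F$, travels in $F$
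through the band $\beta$, and returns to $S$ along $C_2$. It crosses
$\delta\times[1/3,1]$ exactly once, so its linking number with $A_0$ is
$\pm1$. In the $n$-fold cover of $h$ branched along $A_0$, both $S^c$ and $h'$
lift to $n$ disjoint copies. After possibly interchanging the names of the
caps, we can number the lifts $h'^{\,j}$ of $h'$ so that, in the lift of $S^c$
bounded by $\gamma^j$,
$$C_1 \text{ passes over } h'^{\,j}\qquad\text{and}\qquad
C_2\text{ passes over } h'^{\,j+1}.$$
Let $W$ be the union of the preimage of $h\smallsetminus\interior h'$ and the
handles $h'^{\,j}$ with $j\in I$. For $j\in I$, surger the $j$th lift of $S$
along $C_1$. For $j\in(I-1)\smallsetminus I$, surger it along $C_2$. The caps
that are used lie in $W$, and the lifts of $S^c$ are disjoint. So the circles
$\gamma^j$, $j\in I\cup(I-1)$, bound disjoint disks in $W$ which miss the
branch set.

Finally, pass to the cover branched along $A_0\cup A_1$. The $3$-balls of
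$A_1$ lie in $h'$, so over $h\smallsetminus\interior h'$ the cover has not
changed. Over $h'$ it is the cover branched along $A_1$. By hypothesis, the
attaching circles of the handles $h'^{\,j}$, $j\in I$, bound disjoint disks in
the preimage of $T_1\smallsetminus A_1$. By (a), tubular neighborhoods of
these disks are $2$-handles attached with the same framings as the
$h'^{\,j}$. The preimage of $T$ therefore contains a copy of $W$, in which the
handles miss the branch set, and with it the required disks.
\end{proof}

\begin{proposition}\label{three}
Every Casson tower $T$ of height three contains a trivial system $A$ such
that, for all $n\geq 2$, the whole of $\Z/n$ is slice for $(T,A)$.
\end{proposition}

\begin{proof}
Apply lemma \ref{top} to each kinky handle in the third stage, and then lemma
\ref{shift} to the second and the first stages. Given $n$, let
$I=\{0,2,\ldots,2\lfloor n/2\rfloor-2\}$. Then $I\cap(I+1)=\emptyset$, so
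$I\cup(I-1)\cup(I-2)$ is slice for $(T,A)$. This set is all of $\Z/n$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $R$ be a slice $\R^4$. Write $D$ for the unit $4$-ball and $D(r)$ for the
concentric ball of radius $r$. Let $H_0\subset D$ be a tubular neighborhood of
the slice disks, viewed as a union of $2$-handles attached to their exterior.
Embed the Casson handles in $H_0$ as above, and let $H_k$ be the union of the
$2$-handles which remain after $3k$ stages. Then
$$R=\interior D\smallsetminus\bigcap_k H_k,$$
and $T_k=H_k\smallsetminus\interior H_{k+1}$ is a disjoint union of towers of
height three. Let $\mathcal A_k\subset T_k$ be the union of the trivial
systems given by proposition \ref{three}. We take $H_k$ and $\mathcal A_k$ to
be radial near $\partial D$.

We construct inductively oriented boundary parallel disks
$P_k\subset D\smallsetminus H_k$ and radii $r_k<r_k'<r_{k+1}$ tending to $1$.
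Start with any small boundary parallel disk $P_0$ which misses $H_0$. Given
$P_k$, choose $r_k$ so that $P_k$ and $H_k$ are radial outside $D(r_k)$, and
so that $D(r_k)$ contains the attaching circles of $H_k$ in its interior. For
each $n$ with $2\leq n\leq k$, fix the disks in the $n$-fold covers of the
towers $T_k$ provided by proposition \ref{three}. Choose $r_k'$ so that the
projections of all these disks lie in $\interior D(r_k')$, and so that
$\mathcal A_k$ and $H_{k+1}$ are radial outside $D(r_k')$.

By (b), $P_k\cup\mathcal A_k$ is a trivial system in $D$. Join its components
into a single disk by orientation-compatible bands, along arcs in
$\partial D$ whose interiors miss the $3$-balls of the system. The resulting
disk is boundary parallel. The set $H_{k+1}\cap\partial D$ is a tubular
neighborhood of a link which is disjoint from $P_k\cup\mathcal A_k$, so the
arcs can be isotoped off it. Push the bands into
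$D\smallsetminus D(r_k')$, and call the result $P_{k+1}$. Then $P_{k+1}$
misses $H_{k+1}$, and it coincides with $P_k\cup\mathcal A_k$ in $D(r_k')$.

The compact sets $X_k=D(r_k)\smallsetminus\interior H_k$ exhaust $R$. The
disks $P_k\cap D(r_k)$ form an increasing sequence, each in the interior of
the next. Their union $P$ meets $X_k$ in $P_k\cap D(r_k)$, so it is a smooth
proper plane in $R$. A loop in $X_k\smallsetminus P$ does not link
$\mathcal A_k$, whose $3$-balls lie in $H_k$. Its linking number with $P_l$ in
$D$ is therefore independent of $l\geq k$, and equals its linking number with
$P$ in $R$.

Fix $n\geq2$. Let $(\widetilde R,\widetilde P)$ be the $n$-fold cyclic cover
of $R$ branched along $P$, let $k\geq n$, and let $\widetilde X_k$ be the
preimage of $X_k$. The cover of $D(r_k)$ branched along the boundary parallel
disk $P_k\cap D(r_k)$ is a standard ball pair $(B^4,B^2)$. It is obtained from
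$(\widetilde X_k,\widetilde X_k\cap\widetilde P)$ by attaching $2$-handles,
away from the branch set, along all the lifts of the attaching circles of
$H_k$.

On the other hand, over $T_k\cap D(r_k')$ the cover $\widetilde R$ agrees with
the covers in proposition \ref{three}. So the same lifts bound disjoint disks
in $\widetilde R\smallsetminus\widetilde P$ which meet $\widetilde X_k$ only
along their boundaries, and by (a) these disks induce the same framings. Let
$\mathcal B_k\subset\widetilde R$ be the union of $\widetilde X_k$ with
tubular neighborhoods of the disks. Then
$$(\mathcal B_k,\mathcal B_k\cap\widetilde P)\cong(B^4,B^2).$$
Every compact subset of $\widetilde R$ lies in the interior of some
$\mathcal B_k$, so after passing to a subsequence each of these balls is
contained in the interior of the next. By the disk theorem for pairs, the
region between two consecutive ones is diffeomorphic to
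$(S^3,S^1)\times[0,1]$. Hence
$(\widetilde R,\widetilde P)\cong(\R^4,\R^2)$.
\end{proof}

Note that the balls $\mathcal B_k$ need not be invariant under the deck group,
since the choice of a cap in lemma \ref{shift} depends on the sheet. This is
what allows the quotient to be exotic.

\section{Orbit spaces and definite forms}\label{definite}

In this section we prove theorem \ref{obstruction}. A smooth action on the
standard $\R^4$ need not extend smoothly over the point at infinity, so
equivariant gauge theory on closed manifolds does not apply to it directly.
However the associated bundles over lens spaces can always be compactified,
because of the following well-known fact.

\begin{lemma}\label{linear}
Let $E\to L$ be a smooth bundle over a compact manifold, with fiber the
standard $\R^4$ and with a smooth section. Then $E$ is smoothly isomorphic to
a vector bundle.
\end{lemma}

\begin{proof}
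Let $\xi$ be the vertical tangent bundle along the section. Locally on $L$
there are smooth bundle isomorphisms $E\to\xi$ which take the section to zero
and have vertical derivative the identity along it. Two of them differ by a
fiberwise diffeomorphism $\theta$ of $\xi$ which fixes the zero section to
first order. The maps $\theta_t(v)=t^{-1}\theta(tv)$, $0\leq t\leq1$, form a
smooth family of such diffeomorphisms, from the identity to $\theta$. Letting
$t$ be a cutoff function on $L$, one patches the local isomorphisms together,
one chart at a time.
\end{proof}

We use the following result of Baraglia \cite[Theorem 1.1]{Ba}. It holds with
no assumption on the first Betti number, as explained there.

\begin{thm}[Baraglia]\label{baraglia}
Consider a smooth, fiberwise oriented bundle over a compact manifold, with
fiber a closed $4$-manifold $Y$, and with a spin$^c$ structure on the vertical
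tangent bundle. Let $c_1\in H^2(Y;\Z)$ be its Chern class on a fiber, and let
$H^+$ be the bundle of self-dual harmonic $2$-forms. If the $K$-theoretic
Euler class of $H^+\otimes\C$ is non-zero, then $c_1^2\leq\sigma(Y)$.
\end{thm}

\begin{proof}[Proof of theorem \ref{obstruction}]
Let $P\subset R$ be the branch plane, let $M$ be the given smoothing of
$X\smallsetminus\{\mathrm{pt}\}$, and set $G=\Z/n$. Write $R=N\cup U$ and
$M=N'\cup U$, where $N$ and $N'$ are compact submanifolds meeting $U$ in their
common boundary, which is transverse to $P$. Orient $M$ and $R$ compatibly, so
that the form of $X$ is negative definite.

Since $H^2(R;\Z)=0$, there is a smooth function $f\colon R\to\C$ with $0$ as a
regular value and $f^{-1}(0)=P$. Extend $f|_U$ to a smooth function
$f'\colon M\to\C$ with $0$ as a regular value. Set
$$\widetilde R=\{(x,z)\in R\times\C: z^n=f(x)\},\qquad
\widetilde M=\{(x,z)\in M\times\C: z^n=f'(x)\}.$$
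These are smooth manifolds, on which $G$ acts by multiplying $z$ by roots of
unity. The first is the cyclic branched cover in the statement, so it is
diffeomorphic to $\R^4$. The two manifolds agree equivariantly over $U$.
Therefore $\widetilde M$ has a standard end, and adding a point gives a closed
smooth manifold $Y$. The group $G$ acts on $Y$ by homeomorphisms, with
quotient map $q\colon Y\to X$ of degree $n$. By transfer, the $G$-invariant
part of $H^2(Y;\R)$ is $q^*H^2(X;\R)$. In particular it is negative definite.

We first compute the signature of $Y$. Let $\widetilde N$ and $\widetilde N'$
be the preimages of $N$ and $N'$. The closed manifold
$\widetilde N'\cup-\widetilde N$ is a smooth cyclic cover of $N'\cup-N$. Its
branch surface is the zero set of a function, so it has trivial normal bundle,
and the signature formula for branched covers \cite{H} gives
$$\sigma(\widetilde N')-\sigma(\widetilde N)
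=n\bigl(\sigma(N')-\sigma(N)\bigr).$$
The manifolds $N$, $\widetilde N$, $X\smallsetminus\interior N'$ and
$Y\smallsetminus\interior\widetilde N'$ all embed topologically in $S^4$, so
their signatures vanish. By Novikov additivity, $\sigma(Y)=n\,\sigma(X)$.

Now let $G$ act on $S=S^{2m+1}\subset\C^{m+1}$ by scalars, and let $L=S/G$. The
bundle $S\times_G\widetilde R\to L$ has a section, given by a fixed point. By
lemma \ref{linear} it is a vector bundle, and its fiberwise one-point
compactification is a smooth $S^4$-bundle. Remove $S\times_G\widetilde N$ from
this bundle and glue in $S\times_G\widetilde N'$. The result is a smooth
bundle $\mathcal Y\to L$ with fiber $Y$, in which the complement of the
section at infinity is $S\times_G\widetilde M$.

Let $c\in H^2(X;\Z)\cong H^2(M;\Z)$ be a characteristic element, and choose a
spin$^c$ structure on $M$ with Chern class $c$. As $\widetilde M$ is a regular
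level set of the invariant function $z^n-f'(x)$, there is an equivariant
isomorphism
$$T\widetilde M\oplus\C\;\cong\;q^*TM\oplus\C_1,$$
where $\C$ and $\C_1$ denote the product line bundles on which $G$ acts with
weights $0$ and $1$. This gives a spin$^c$ structure on the vertical tangent
bundle of $S\times_G\widetilde M$. It extends over $\mathcal Y$, because the
section at infinity has codimension four. Its Chern class on a fiber is
$q^*c$, and $(q^*c)^2=n\,c^2$.

It remains to find the Euler class. Choose a $G$-invariant maximal positive
subspace $V\subset H^2(Y;\R)$. The second cohomology of the fibers of
$\mathcal Y$ is the flat bundle $S\times_GH^2(Y;\R)$, and any two maximal
positive subbundles of it are isomorphic. So $H^+\cong S\times_GV$. Since the
invariant classes are negative, a generator $g$ of $G$ fixes no non-zero
vector of $V$. The Euler class of $H^+\otimes\C$ is the image in $K^0(L)$ of
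the virtual representation $\sum(-1)^i\Lambda^i(V\otimes\C)$. This element is
non-zero, as its character at $g$ is $\det(1-g|_V)\neq0$. For a group of prime
power order, the map from the representation ring to
$\varprojlim_mK^0(S^{2m+1}/G)$ is injective \cite{A}. Hence the Euler class is
non-zero when $m$ is large.

Theorem \ref{baraglia} now gives $n\,c^2\leq n\,\sigma(X)$. Thus every
characteristic element of the negative definite unimodular form of $X$
satisfies $c^2\leq-b_2(X)$. By Elkies' theorem \cite{E}, a form with this
property is diagonalizable.
\end{proof}

Recall that Freedman's original exotic $\R^4$, which we denote by $R_F$, is
diffeomorphic outside compact sets to a smoothing $M_F$ of a punctured closed
simply connected manifold with the non-diagonalizable definite form
$E_8\oplus\langle1\rangle$; see \cite{G1}, \cite[Section 9.4]{GS}. The
universal $\R^4$ contains every smoothing of $\R^4$ as an open subset
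\cite{FT}.

\begin{corollary}\label{large}
Let $R$ be a smoothing of $\R^4$ which contains $R_F$ as an open subset, for
example $R_F$ itself or the universal $\R^4$. If $n$ is a prime power, then
the $n$-fold cyclic cover of $R$ branched along a smooth proper plane is never
the standard $\R^4$.
\end{corollary}

\begin{proof}
Choose a topological ball $B\subset R_F$ with bicollared boundary, so large
that a neighborhood of $R_F\smallsetminus\interior B$ is identified with a
neighborhood of the end of $M_F$. The sphere $\partial B$ then bounds a
compact region $M_0\subset M_F$, and
$M=(R\smallsetminus\interior B)\cup M_0$ is a smooth manifold which agrees
with $R$ outside compact sets. By the topological Schoenflies theorem, both
$R\smallsetminus\interior B$ and $R_F\smallsetminus\interior B$ are
homeomorphic to $\partial B\times[0,\infty)$. So $M$ is homeomorphic to $M_F$,
and theorem \ref{obstruction} applies.
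\end{proof}

Two cases of question \ref{question} are not decided by our methods. We do not
know whether every exotic $\R^4$ which embeds in the standard one is an orbit
space, since the proof of theorem \ref{main} uses the Casson handles
explicitly. We also do not know whether $R_F$ is an orbit space for an order
such as $n=6$. When $n$ is not a prime power, the Euler class in the proof
above can vanish over every lens space.

\end{document}
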